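\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}

\newcommand\ZZ{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\FF{\mathbb F}
\newcommand\g{\mathfrak g}
\newcommand\mc{\mathcal}
\newcommand\mk{\mathfrak}
\newcommand\ov{\overline}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Linear quotients of 3-manifold groups]{Zariski dense representations and finite simple quotients of 3-manifold groups}
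\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a closed hyperbolic $3$-manifold maps onto $\SL_n(\ZZ)$, and onto $\SL_n(\FF_q)$ for every $q$, as soon as $n$ is large enough. The same holds for every compact orientable $3$-manifold with empty or toroidal boundary whose group is not virtually solvable. The homomorphisms are obtained by bending permutation representations along a hyperplane in a cube complex. For knots we also treat small rank and the other Lie types: the group of a non-trivial knot has a Zariski dense representation in every connected complex semisimple group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A representation of a group in a complex algebraic group $G$ is \emph{Zariski dense} if its image lies in no proper algebraic subgroup. By strong approximation, a Zariski dense representation of a finitely generated group in a simple group $G$ gives infinitely many finite simple quotients of the same Lie type as $G$. The holonomy of a hyperbolic $3$-manifold of finite volume gives in this way the quotients $\PSL_2(\FF_p)$ of Long and Reid \cite{LR}. The problem we consider is to find which other simple groups, algebraic or finite, are reached by a given $3$-manifold group.

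Much is known in dimension two. Higman conjectured that every non-elementary Fuchsian group maps onto all but finitely many alternating groups. Conder \cite{Conder} treated the $(2,3,7)$ triangle group by joining coset diagrams, and the conjecture was proved by Everitt \cite{Everitt}; see also Liebeck and Shalev \cite{LS}. Lucchini, Tamburini and Wilson \cite{LTW} used a linear version of the joining to map the $(2,3,7)$ group onto $\SL_n(\ZZ)$, and onto elementary groups over other rings, for large $n$. Larsen, Lubotzky and Marion \cite{LLM} obtained Zariski dense representations of triangle groups by deforming the principal $\PSL_2$. Alternating quotients of free groups and of right-angled Coxeter groups are studied in \cite{Wilton} and \cite{Buran}.

In dimension three, Agol's theorem \cite{Agol} shows that a closed hyperbolic $3$-manifold group is large: a subgroup of finite index maps onto the free group $F_2$. Inducing from such subgroups gives big families of representations, as in the work of Friedl and Heusener on knot groups \cite{FH}. However, induced representations are never Zariski dense, and a large group such as $F_2\wr\ZZ/2$ may have no non-abelian simple quotient. To our knowledge, it was open whether every closed hyperbolic $3$-manifold group has finite simple quotients of arbitrarily large rank. We refer to Dunfield and Thurston \cite{DT} for the simple quotients of random $3$-manifolds, and to \cite{CCKW} for the problem in the setting of hyperbolic groups.

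For an associative ring $R$ with unit, let $\EL_n(R)\subset\GL_n(R)$ be the group generated by the elementary matrices. Our main result is the following (see Theorem \ref{main} for a version for cubulated hyperbolic groups).

\begin{theorem}\label{main-intro}
Let $M$ be a compact connected orientable $3$-manifold with empty or toroidal boundary, and assume that $\pi_1(M)$ is not virtually solvable. For every $d$ there is an $n_0$ such that, for all $n\ge n_0$, the group $\pi_1(M)$ maps onto
\begin{enumerate}
\item[i)] the group $\EL_n(R)$, for every ring $R$ generated by $d$ elements;
\item[ii)] the alternating group $\Alt(n)$.
\end{enumerate}
\end{theorem}

Taking $d=1$, we find that $\pi_1(M)$ maps onto $\SL_n(\ZZ)$, so that it has a Zariski dense representation in $\SL_n(\CC)$, and that it maps onto $\PSL_n(\FF_q)$ for every prime power $q$. The bound $n_0$ must depend on $M$, as connected sums of lens spaces show, and we do not estimate it.

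The proof extends the joining of coset diagrams from triangle groups to groups acting on cube complexes. We bend a representation along a hyperplane, in the spirit of Thurston and of Johnson and Millson \cite{JM}. The hyperplane may cross its translates, as it must for a non-Haken manifold. This does no harm if the bending matrices of crossing translates have disjoint supports, and separability provides permutation representations in which they do. The difficulty is that separability controls only a small part of such a representation. The central step, Proposition \ref{primitive}, shows that this small part can be designed so as to force a primitive action.

For knots, we can reach all ranks and all types.

\begin{theorem}\label{knot-intro}
Let $\pi$ be the group of a non-trivial knot in $S^3$. Then $\pi$ has a Zariski dense representation in every connected complex semisimple group. For every irreducible Dynkin diagram $\mathsf X$ and all but finitely many primes $p$, it maps onto the finite simple group $\mathsf X(p^e)$ for infinitely many $e$.
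\end{theorem}

For $\SL_2$ this comes from the work of Kronheimer and Mrowka \cite{KM}, which we use. For torus knots and hyperbolic knots it follows by combining the method of \cite{LLM} with known cohomology computations \cite{MFP}. The new case is that of satellite knots.

The paper is organized as follows.

{\bf Section \ref{generalities}} fixes a hyperplane and collects the facts on hyperbolic groups that we use.

In {\bf Section \ref{bending}} we define bending, and in {\bf Section \ref{chains}} we use it to join finite $\Gamma$-sets into chains.

{\bf Section \ref{statement}} contains the general form of the main theorem and the deduction of Theorem \ref{main-intro}. The proof occupies {\bf Section \ref{proof}}.

Theorem \ref{knot-intro} is proved in {\bf Section \ref{knots}}, which is independent of the others.

\section{Notation and generalities on cubulated hyperbolic groups}\label{generalities}

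Until the end of Section \ref{proof}, $\Gamma$ is a non-elementary hyperbolic group with no non-trivial finite normal subgroup, acting properly and cocompactly on a CAT(0) cube complex $X$. After subdividing $X$, we assume that no element of $\Gamma$ exchanges the two sides of a hyperplane. We let $\ov X=X^0\cup\partial\Gamma$ be the compactification of the vertex set. The limit set of a subgroup $K$ is $\Lambda K$, and the attracting and repelling points of an element $\gamma$ of infinite order are $\gamma^+$ and $\gamma^-$.

We use the following standard facts.
\begin{enumerate}
\item[(F1)] A subgroup $K$ acts properly discontinuously on $\ov X\setminus\Lambda K$. If $K$ is quasiconvex and $\gamma^+\in\Lambda K$, then a non-trivial power of $\gamma$ lies in $K$.
\item[(F2)] If $N$ is an infinite normal subgroup, the pairs $(\gamma^+,\gamma^-)$ with $\gamma\in N$ are dense in $\partial\Gamma\times\partial\Gamma$. Hence every coset $cN$ contains an element of infinite order with both fixed points in a prescribed non-empty open subset of $\partial\Gamma$: take $\gamma^nc\gamma^n$, with $c\gamma^+\neq\gamma^-$ and $n$ large.
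\end{enumerate}

\begin{lem}\label{generic}
The points of $\partial\Gamma$ with trivial stabilizer form a dense $G_\delta$ set.
\end{lem}
\begin{proof}
Suppose that $g$ fixes an open set pointwise, and choose $\gamma$ with $\gamma^-$ in this set. Any compact subset of $\partial\Gamma\setminus\{\gamma^+\}$ is fixed pointwise by $\gamma^ng\gamma^{-n}$ for large $n$. The stabilizer of three points is finite, so one conjugate occurs infinitely often, and it acts trivially on $\partial\Gamma$. The kernel of this action is finite and normal, so $g=1$. We conclude by Baire's theorem.
\end{proof}

\begin{theorem}[Agol \cite{Agol}, Haglund--Wise \cite{HW}]\label{separable}
If $K\subset\Gamma$ is a quasiconvex subgroup and $D\subset\Gamma\setminus K$ is finite, there is a subgroup of finite index which contains $K$ and is disjoint from $D$.
\end{theorem}

\begin{theorem}[Mart\'inez-Pedroza \cite{MP}]\label{combination}
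Let $K$ be quasiconvex and let $g$ have infinite order. Suppose that no non-trivial element of $K$ preserves $\{g^+,g^-\}$. Then, for all large $n$, the subgroup $\langle K,g^n\rangle$ is the free product $K*\langle g^n\rangle$ and is quasiconvex.
\end{theorem}

This is Theorem 1.1 of \cite{MP}, applied with the stabilizer of $\{g^+,g^-\}$ as peripheral subgroup. Since that subgroup is virtually cyclic, relative quasiconvexity agrees with quasiconvexity \cite{Hruska}.

An element of infinite order has a combinatorial axis in $X$ \cite{Haglund}. We fix a hyperplane $W$ crossing such an axis, and let $H$ be its stabilizer. The group $H$ acts cocompactly on $W$, so it is quasiconvex.

If two sequences of vertices on opposite sides of $W$ converge to the same point, then so do the points where the geodesics between them cross $W$, and the limit lies in $\Lambda H$. Thus the two sides of $W$ give a partition into open $H$-invariant sets
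\[
\ov X\setminus\Lambda H=O^+\sqcup O^-.
\]
The axis crosses $W$ only once, so by (F1) its endpoints are not in $\Lambda H$. Hence both $O^+$ and $O^-$ meet $\partial\Gamma$.

Let $W^\pm$ be the set of endpoints in $O^\pm$ of the edges dual to $W$. Each of $W^\pm$ spans a connected graph, whose edges are dual to hyperplanes crossing $W$. We fix a base vertex $o\in W^+$. By cocompactness there is a finite set $D_0\subset\Gamma\setminus H$ such that $gW$ crosses $W$ if and only if $g\in HD_0H$.

\begin{lem}\label{pingpong}
Let $V_1,\dots,V_r$ be open subsets of $\ov X\setminus\Lambda H$ such that the sets $hV_i$, for $h\in H$ and $1\le i\le r$, are pairwise disjoint, and let $\mc V$ be the union of the $hV_i$. Let $g_i$ have infinite order and both fixed points in $V_i$. Put $f_i=g_i^{n_i}$, where each $n_i$ is large enough in terms of the preceding ones. Then $K=\langle H,f_1,\dots,f_r\rangle$ is quasiconvex, it equals $H*\langle f_1\rangle*\dots*\langle f_r\rangle$, and
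\[
f_i^j(\ov X\setminus V_i)\subset V_i\quad(j\neq0),\qquad k(\ov X\setminus\mc V)\subset\mc V\quad(k\in K\setminus H).
\]
More precisely, if the reduced word for $k$ begins with $hf_i^j$, where $h\in H$ and $j\ne0$, then $k(\ov X\setminus\mc V)\subset hf_i^j(\ov X\setminus V_i)$.
\end{lem}
\begin{proof}
The first inclusion holds for large $n_i$ by north-south dynamics, and the others follow by induction on the length of the word. In particular, every non-trivial element of $\langle H,f_1,\dots,f_{i-1}\rangle$ moves $V_i$ off itself. So Theorem \ref{combination} applies at each step.
\end{proof}

\section{Bending along a hyperplane}\label{bending}

Let $\rho:\Gamma\to G$ be a homomorphism to any group. Let $A\in G$ commute with $\rho(H)$, and with $\rho(g)A\rho(g)^{-1}$ whenever $gW$ crosses $W$. For an oriented edge $e$ which crosses $gW$ from $gO^+$ to $gO^-$, set
\[
\tau(e)=\rho(g)A\rho(g)^{-1}.
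\]
Assign the inverse to the opposite edge, and $1$ to edges which are dual to no translate of $W$. For an edge path $e_1,\dots,e_l$ from $v$ to $v'$, put $\tau(v\to v')=\tau(e_l)\cdots\tau(e_1)$. The product around a square is trivial and $X$ is simply connected, so this depends only on $v$ and $v'$. This is a version of the map to a right-angled Artin group in \cite{HW}.

Since $\tau(\gamma v\to\gamma v')=\rho(\gamma)\tau(v\to v')\rho(\gamma)^{-1}$, the formula
\begin{equation}\label{bend}
\rho_A(\gamma)=\tau(\gamma o\to o)\,\rho(\gamma)
\end{equation}
defines a homomorphism $\rho_A:\Gamma\to G$. We compute it along a geodesic from $\gamma o$ to $o$, which crosses once each hyperplane separating these two vertices, and no other.

\begin{defin}
A subset $\Pi$ of a $\Gamma$-set $\Omega$ is a \emph{set of ports} if $H$ fixes $\Pi$ pointwise and $g\Pi\cap\Pi=\emptyset$ for all $g\in D_0$. A \emph{block} is a finite transitive $\Gamma$-set with a chosen port.
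\end{defin}

Any permutation $A$ supported on a set of ports $\Pi$ satisfies the two commutation conditions. If $\Omega$ is finite, so does any invertible matrix indexed by $\Omega$ which agrees with the identity outside $\Pi\times\Pi$. When $A$ is a permutation, we write $\gamma y$ for the original action and $\gamma*y$ for the bent one. The \emph{trajectory} of $y$ under $\gamma$ is the sequence of points obtained from $\gamma y$ by applying the factors of $\tau(\gamma o\to o)$ in turn. Since $gAg^{-1}$ is supported on $g\Pi$,
\begin{equation}\label{unbent}
\gamma*y=\gamma y\quad\text{if no $gW$ with $\gamma y\in g\Pi$ separates $o$ from $\gamma o$.}
\end{equation}

\begin{lem}\label{still-ports}
If $A$ is a permutation supported on $\Pi$, then $\Pi$ is also a set of ports for the bent action.
\end{lem}
\begin{proof}
For $v,v'\in W^+$, the permutation $\tau(v\to v')$ fixes $\Pi$ pointwise, because it can be computed along a path crossing only hyperplanes which cross $W$. Hence $h*z=z$ for $h\in H$ and $z\in\Pi$. If $gW$ crosses $W$, there is a vertex $v\in W^+\cap gW^+$, and $\tau(go\to v)$ fixes $g\Pi$ pointwise. So $g*z=\tau(v\to o)\,gz$. This is not in $\Pi$, since $gz\notin\Pi$.
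\end{proof}

\section{Chains of $\Gamma$-sets}\label{chains}

We first construct a finite $\Gamma$-set with two ports along which it can be cut without being disconnected.

\begin{lem}\label{basic-block}
There are a finite transitive $\Gamma$-set $B$, a set of two ports $\{p,q\}\subset B$, and an element $t\in\Gamma$ with the following properties.
\begin{enumerate}
\item[(i)] The element $t$ fixes $p$ and $q$, and $o\in tO^-$. Every translate $gW\neq tW$ which separates $o$ from $to$ satisfies $g\{p,q\}\cap\{p,q\}=\emptyset$.
\item[(ii)] For all $y,y'\in B$ there is an $s\in\Gamma$ with $sy=y'$ such that no $gW$ with $y'\in g\{p,q\}$ separates $o$ from $so$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose three boundary points with trivial stabilizers and in distinct orbits, two in $O^+$ and one in $O^-$. Take small neighborhoods $V^+,V'\subset O^+$ and $V^-\subset O^-$ of these points. By (F1) and (F2), Lemma \ref{pingpong} applies to $V_1=V^+\cup V^-$ and $V_2=V'$, with $g_1^\pm\in V^\pm$, and we may assume that $\mc V$ misses $o$ and $D_0o$. We get a quasiconvex subgroup
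\[
L=H*\langle t\rangle*\langle a\rangle,
\]
disjoint from $D_0$, with $t^{\pm j}(\ov X\setminus V_1)\subset V^\pm$ for $j>0$.

For $k\in L$, the vertex $ko$ lies in $O^-$ exactly when the reduced word for $k$ begins with $ht^j$, with $j<0$. So $ko$ and $kto$ are on opposite sides of $W$ exactly when $kt\in H$. In other words, $tW$ is the only $L$-translate of $W$ separating $o$ from $to$, and $o\in tO^-$.

Let $L'$ be the kernel of the map $L\to\ZZ/2$ which kills $H$ and $t$ but not $a$. The points $p=L'$ and $q=aL'$ of $\Gamma/L'$ are fixed by $H$ and $t$, and $g\{p,q\}\cap\{p,q\}=\emptyset$ for $g\notin L$. Thus they form a set of ports satisfying (i). Only finitely many inequalities are involved, so by Theorem \ref{separable} the same holds in a finite quotient $B$ of $\Gamma/L'$.

For (ii), call a pair $(e,y)$, with $e$ an edge and $y\in B$, \emph{forbidden} if $e$ is dual to some $gW$ with $y\in g\{p,q\}$. Consider the equivalence relation on $X^0\times B$ generated by the diagonal action of $\Gamma$ and by moving along the pairs which are not forbidden. Statement (ii) says that $(o,y)$ and $(o,y')$ are equivalent. Since $X$ is connected and $B$ is transitive, it is enough to show that the two ends of a forbidden pair are equivalent.

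Up to translation, the pair is $(e,z)$ with $e$ dual to $W$ and $z\in\{p,q\}$. As $\{p,q\}$ is a set of ports, all points of $W^+\times\{z\}$ are equivalent, and so are all points of $W^-\times\{z\}$. By (i), a geodesic from $(o,z)$ to $(to,z)=t(o,z)$ contains exactly one forbidden pair, which is dual to $tW$. The two ends of that pair are therefore equivalent, and we translate by $t^{-1}$.
\end{proof}

We fix $B$, $p$, $q$, $t$ and put $m=|B|$. We also fix a finite symmetric generating set $S$ of $\Gamma$ which contains $t$ and an element $s$ as in (ii) for each pair $y,y'$.

Let $C_0,\dots,C_l$ be transitive $\Gamma$-sets with ports $c_0,\dots,c_l$. Let $Z$ be $\ZZ$, or $\ZZ/k$ with $k>2l+1$. Consider
\[
\Omega=(B\times Z)\sqcup C_0\sqcup\dots\sqcup C_l,
\]
where $\Gamma$ acts trivially on $Z$. The points $(p,i)$, $(q,i)$ and $c_j$ form a set of ports. Let $A$ be the product of the shift $(p,i)\mapsto(p,i+1)$ and the $3$-cycles
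\[
\big(c_j\ \ (q,2j)\ \ (q,2j+1)\big),\qquad 0\le j\le l.
\]

\begin{defin}
The set $\Omega$, with the action bent by $A$, is the \emph{chain} of length $|Z|$ with pendants $C_0,\dots,C_l$. The \emph{periodic chain} is $B\times\ZZ$, bent by the shift alone. We denote by $N$ the kernel of the action on the periodic chain.
\end{defin}

The action on the periodic chain commutes with translations in $\ZZ$ and lifts the action on $B$. So $\Gamma/N$ embeds in $\ZZ\wr\Sym(B)$, and $N$ is infinite.

\begin{lem}\label{chain-lemma}
Every chain has the following properties.
\begin{enumerate}
\item[(i)] We have $t*(p,i)=(p,i+1)$, and $s*(y,i)=(y',i)$ for $s,y,y'$ as in Lemma \ref{basic-block}(ii).
\item[(ii)] The action is transitive.
\item[(iii)] A given $\gamma$ acts on $B\times\{i\}$ as in the periodic chain (modulo $k$), unless $i$ is within a distance of $0$ which is bounded in terms of $\gamma$ and $l$.
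\item[(iv)] If $\Omega$ is finite and $k$ is odd, the bent and the original actions have the same sign character.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from Lemma \ref{basic-block} and \eqref{bend}. Part (iii) holds because a trajectory has bounded length, and part (iv) because $A$ is even.

By (i), the set $B\times Z$ lies in one orbit. For any $(v,y)\in X^0\times\Omega$, consider the bent orbit of $\tau(v\to o)y$. It does not change under the diagonal action of $\Gamma$, nor when we move along an edge $e$ and apply $\tau(e)$. By the proof of Lemma \ref{basic-block}(ii), it is the orbit of $B\times Z$ whenever $y\in B\times Z$. Now let $y=gc_j\in C_j$, and follow a path from $o$ which crosses $gW$. At some edge the point $y$ is moved for the first time, and it is moved into $B\times Z$. This proves (ii).
\end{proof}

\section{Statement of the main theorem}\label{statement}

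\begin{theorem}\label{main}
Let $\Gamma$ be a non-elementary hyperbolic group, with no non-trivial finite normal subgroup, which acts properly and cocompactly on a CAT(0) cube complex. For every $d$ there is an $n_0$ such that, for all $n\ge n_0$, the group $\Gamma$ maps onto
\begin{enumerate}
\item[(i)] $\EL_n(R)$, where $R=\ZZ\langle r_1,\dots,r_d\rangle$ is the free associative ring;
\item[(ii)] $\Alt(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{main-intro}]
It is enough to find a quotient of $\pi_1(M)$ satisfying the hypotheses. By geometrization there are three cases.

If $M$ is hyperbolic, Dehn filling gives a quotient which is the group of a closed hyperbolic $3$-manifold. This group is torsion free, and it is cubulated by \cite{KaM} and \cite{BW}.

If $M$ is Seifert fibered, its base orbifold is hyperbolic. The orbifold group is a non-elementary discrete group of isometries of the hyperbolic plane, so it has no non-trivial finite normal subgroup. Either it is virtually free, and acts properly and cocompactly on a tree, or it is cocompact, and is cubulated by closed geodesics \cite{BW}.

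Otherwise $M$ is a non-trivial connected sum or has a non-trivial torus decomposition. In the second case some piece has a group which is not virtually abelian, and we cut along a torus adjacent to it. In both cases $\pi_1(M)$ splits over a subgroup $C$ which is trivial or isomorphic to $\ZZ^2$. The splitting is either $A_1*_CA_2$ with $[A_1:C]\ge3$ and $[A_2:C]\ge2$, or an HNN extension of $A_1$ with $[A_1:C]\ge 3$. The subgroup $C$ is separable, by residual finiteness or by \cite{Hamilton}, so the inequalities persist in a finite quotient. As in \cite{Lubotzky}, replacing the vertex and edge groups by their images gives a non-elementary virtually free quotient of $\pi_1(M)$. We then divide by its maximal finite normal subgroup.
\end{proof}

\section{Proof of the main theorem}\label{proof}

The proof has three steps. We find a pendant which makes an infinite chain primitive. We then close the chain up and add a linear bend. Finally, we adjust the degree and the sign.

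\subsection{A primitive chain}

Let $C_1,\dots,C_l$ be blocks. If $U\supset H$ is a subgroup disjoint from $D_0$, the base point $x$ of $\Gamma/U$ is a port. Let $\Omega(U)$ be the infinite chain with pendants $C_0=\Gamma/U,C_1,\dots,C_l$. We write
\[
\Omega(U)=P\sqcup\Gamma/U,
\]
where the set $P$ does not depend on $U$. For points of $\Gamma/U$, formula \eqref{unbent} reads
\begin{equation}\label{unbent2}
\gamma*(gx)=\gamma gx\quad\text{if no $guW$, with $u\in U$, separates $o$ from $\gamma^{-1}o$.}
\end{equation}

\begin{lem}\label{approx}
Given finite sets $T\subset\Gamma$ and $\Sigma\subset\Gamma/H$, there is a finite set $D$, with $D_0\subset D\subset\Gamma\setminus H$, such that the following holds. If $U\cap D=\emptyset$, the projection $\pr:\Omega(H)\to\Omega(U)$ is injective on $\Sigma$, and $\pr(\gamma*y)=\gamma*\pr(y)$ for all $\gamma\in T$ and $y\in P\cup\Sigma$.
\end{lem}
\begin{proof}
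The trajectories in question involve finitely many permutations $gA^{\pm1}g^{-1}$, and each moves only one point $gx$ of $\Gamma/H$. So they visit finitely many points of $\Gamma/H$. It suffices that $\pr$ be injective on the set formed by these points, the points $gx$, and $\Sigma$.
\end{proof}

\begin{prop}\label{primitive}
There is a subgroup $U$ of finite index such that $\Gamma$ acts primitively on $\Omega(U)$ and $N$ acts transitively. Given finitely many lists $(C_1,\dots,C_l)$, one subgroup $U$ can be chosen for all of them.
\end{prop}

\begin{proof}
We make a sequence of choices and then check that they work. Each list imposes finitely many conditions on each choice, so we write the proof for a single list.

\smallskip\noindent
{\bf a) A bound on the size of classes.} Suppose that in the periodic chain the elements of $S$ change the $\ZZ$-coordinate by at most $c$, and put $b=2cm$. Let $U$ have finite index. By Lemma \ref{chain-lemma}(iii), any finite subset of the Schreier graph of $\Omega(U)$ is separated from infinity by the $b$ points $(y,i)$ with $r\le|i|<r+c$, for $r$ large. So this graph contains at most $b$ pairwise disjoint rays.

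Suppose that an invariant equivalence relation on $\Omega(U)$ has infinitely many classes. The Schreier graph of the quotient contains a ray, and the lifts of this ray are pairwise disjoint. Hence the classes have at most $b$ elements. The bound $b$ does not depend on $U$.

\smallskip\noindent
{\bf b) The possible neighbors of $x$ in its class.} Let $\Sigma_0\subset P$ be a finite non-empty set such that $S$ acts on $P\setminus\Sigma_0$ as in the periodic chain, whatever $U$ is. For each $y\in\Sigma_0$ choose $\gamma_y$ with $\gamma_y*y=x$ in $\Omega(H)$. Let $\Sigma\subset\Gamma/H$ be a finite set with $\gamma_y*P\subset P\cup\Sigma$ for all $y\in\Sigma_0$.

\smallskip\noindent
{\bf c) A test element.} By (F2), choose $w\in N$ with $w^\pm\in O^+$. After passing to a power, $w^jo\in O^+$ for all $j$. By \eqref{unbent2}, in $\Omega(H)$ we have $w^{-j}*x=w^{-j}x$, and these points are distinct.

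Since $w\in N$, it fixes all but finitely many points of $P$. So there is a $J\ge1$ such that each $z\in(P\cup\Sigma)\setminus\{x\}$ either is fixed by $w^J$, or belongs to a finite set $\Sigma_1$ of points with infinite $w$-orbit.

Let $z\in\Sigma_1$. The distinct points $w^{-j}*z$ eventually lie in $\Gamma/H$, outside the finite set where the bent and original actions of $w^{-1}$ differ. So there is an $a_z\in\Gamma$ with
\begin{equation}\label{escape}
w^{-j}*z=w^{-j}a_zx\qquad\text{for all large }j.
\end{equation}
We have $a_z\notin H$, because $z\neq x$. We also have $a_z^{-1}w^+\notin\Lambda H$, by (F1), because the orbit is infinite. Choose an open neighborhood $\mc N\subset O^+$ of $w^+$ such that each $a_z^{-1}\mc N$ is contained in $O^+$ or in $O^-$. Fix $j$ so large that \eqref{escape} holds for all $z\in\Sigma_1$ and the vertex $v=w^jo$ lies in $\mc N$.

Let $D$ be given by Lemma \ref{approx} for the elements $\gamma_y$, $w^J$, $w^{-j}$, $w^{-Ji}$ and for the set formed by $\Sigma$ and the points $w^{-Ji}x$, where $0\le i\le b$.

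\smallskip\noindent
{\bf d) The subgroup $U$.} By Lemma \ref{generic}, there is a point $\xi\in\mc N\cap\partial\Gamma$ with trivial stabilizer. Then $a_z^{-1}\xi\notin H\xi$. By (F1), $\xi$ has an open neighborhood $\mc U\subset\mc N$ whose $H$-translates are pairwise disjoint, and such that $H\mc U$ is disjoint from the sets $a_z^{-1}\mc U$ and from the vertices $o$, $Do$, $v$, $a_z^{-1}v$.

Apply Lemma \ref{pingpong} to $2|S|$ disjoint open subsets of $\mc U$ meeting $\partial\Gamma$. By (F2) we can take two of the elements $g_i$ in each coset $sN$, $s\in S$, and we give these two coprime exponents. We obtain $F=\langle f_1,f_2,\dots\rangle$ and a quasiconvex subgroup $K=\langle H,F\rangle$ with
\begin{equation}\label{K}
FN=\Gamma,\qquad k(\ov X\setminus H\mc U)\subset H\mc U\subset O^+\quad\text{for }k\in K\setminus H.
\end{equation}
In particular $K\cap D=\emptyset$. Put $f=f_1$, so that $f^iv\in\mc U$ for $i\ne0$. We claim that, for $z\in\Sigma_1$ and $i\neq0$:
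\begin{enumerate}
\item[($\alpha$)] no $K$-translate of $W$ separates $o$ from any $f_e^{-1}o$, or $v$ from $f^{-i}v$;
\item[($\beta$)] no $K$-translate of $W$ separates $a_z^{-1}v$ from $a_z^{-1}f^{-i}v$;
\item[($\gamma$)] $a_z^{-1}f^ia_z\notin K$.
\end{enumerate}
Claim ($\alpha$) holds because $Ko$ and $Kv$ are contained in $O^+$. The two vertices in ($\beta$) lie in $a_z^{-1}\mc N$, so they are on the same side of $W$. They also lie outside $H\mc U$, so every element of $K\setminus H$ sends both to $O^+$. This proves ($\beta$). The element in ($\gamma$) sends $a_z^{-1}v\notin H\mc U$ to a point outside $H\mc U$, so it is not in $K\setminus H$. It is not in $H$ either, since $a_z^{-1}f^+\notin\Lambda H$.

Finitely many hyperplanes separate two given vertices. So Theorem \ref{separable} gives a subgroup $U\supset K$ of finite index, disjoint from $D$, such that ($\alpha$), ($\beta$), ($\gamma$) hold for $1\le i\le b$ with $U$ in place of $K$.

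\smallskip\noindent
{\bf e) Verification.} We now work in $\Omega(U)$. By ($\alpha$) and \eqref{unbent2}, the group $F$ fixes $x$. Since $FN=\Gamma$, the group $N$ is transitive.

Let $\sim$ be an invariant equivalence relation. All its classes have the same cardinality. Suppose that there are finitely many, so that they are infinite. The elements of $N$ have finite support, so they preserve each class. Hence there is only one class.

Suppose that there are infinitely many classes, each with at least two elements. By a) they have at most $b$ elements. Some class is contained in $P$. Apply elements of $S$ to it, one at a time, so as to bring one of its points to $\Sigma_0$, and stop as soon as the class meets $\Sigma_0$, say at $y$. At this moment the class is still contained in $P$. Applying $\gamma_y$, we find a point $z\in(P\cup\Sigma)\setminus\{x\}$ with $x\sim\pr(z)$.

If $w^J$ fixes $z$, it preserves the class of $x$. This class then contains the $b+1$ distinct points $w^{-Ji}x$, $0\le i\le b$, which is impossible.

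Otherwise $z\in\Sigma_1$, and applying $w^{-j}$ gives $w^{-j}x\sim w^{-j}a_zx$. Put $\delta=w^{-j}fw^j$. By \eqref{unbent2}, ($\alpha$) and ($\beta$),
\[
\delta^i*(w^{-j}x)=w^{-j}x,\qquad \delta^i*(w^{-j}a_zx)=w^{-j}f^ia_zx\qquad(0\le i\le b).
\]
By ($\gamma$), the class of $w^{-j}x$ contains $b+1$ distinct points, which is again impossible. So the action is primitive.
\end{proof}

\subsection{From the infinite chain to elementary matrices}

Let $\Omega_k$ be the chain of length $k$ with the same pendants as the chain $\Omega(U)$ of Proposition \ref{primitive}. Put $n=|\Omega_k|$, and let $\rho_0:\Gamma\to\Sym(n)$ be the bent action.

\begin{prop}\label{closing}
For all large $k$, the image of $\rho_0$ contains $\Alt(n)$. If $k$ is also large in terms of $d$ and the image is equal to $\Alt(n)$, then $\Gamma$ maps onto $\EL_n(R)$.
\end{prop}

\begin{proof}
Set $r_0=1$. Choose $i_0,i'_0,\dots,i_d,i'_d\in\ZZ/k$ at distance at least $\lfloor k/(2d+3)\rfloor$ from each other and from $0$. Writing $E_{y,y'}$ for the matrix units, put
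\[
A'=1+\sum_{j=0}^d r_jE_{(q,i_j),(q,i'_j)}.
\]
This matrix commutes with the permutation $A$ defining the chain, and $AA'$ is supported on the ports. Let $\rho:\Gamma\to\GL_n(R)$ be the original permutation representation bent by $AA'$, and let $G$ be its image.

Fix $\gamma\in\Gamma$. In the product \eqref{bend}, move all permutation matrices to the right. An edge dual to $gW$ then contributes a factor
\[
1\pm\sum_jr_jE_{\theta(gq,i_j),\,\theta(gq,i'_j)},
\]
where $\theta$ is the permutation attached to the rest of the path. For large $k$, the permutation $\theta$ acts near $i_j$ and $i'_j$ as in the periodic chain, where it commutes with translations. No row index of these factors is a column index of any of them. Therefore, for large $k$,
\begin{equation}\label{linear}
\rho(\gamma)=(1+Q_\gamma)\rho_0(\gamma),\qquad Q_\gamma=\sum_{j=0}^d\ \sum_{z\in B\times\ZZ}\mu_\gamma(z)\,r_jE_{z+i_j,\,z+i'_j}.
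\end{equation}
Here $\mu_\gamma$ has finite support and does not depend on $k$. The integer $\mu_\gamma(z)$ counts, with signs, the edges dual to some $gW$ at which the trajectory ending at $z$ in the periodic chain is at the point $(gq,0)$. By Lemma \ref{basic-block},
\begin{equation}\label{mu}
\mu_t(q,0)=1,\qquad\mu_t(p,i)=0,\qquad\mu_s(y',i)=0
\end{equation}
for all $i$ and all $s,y,y'$ as in part (ii) of that lemma. We will use \eqref{linear} for finitely many elements $\gamma$, chosen independently of $k$.

We first show that $G\supset\Alt(n)$. By the Jordan--Wielandt theorem \cite[Theorem 3.3D]{DM}, a primitive group on an infinite set which contains a non-trivial element of finite support contains all even permutations of finite support. So does each of its non-trivial normal subgroups. In particular, the image of $N$ in $\Sym(\Omega(U))$ contains all these permutations.

Fix three points $y_1,y_2,y_3$ of $B\times\ZZ$. Let $Y_0\subset\Omega(U)$ be a finite set, with at least five elements, containing these points, their images under $S$, and all the pendants. Choose finitely many elements of $N$ which induce all the elements of $\Alt(Y_0)$. For large $k$ we regard $Y_0$ as a subset of $\Omega_k$, and these elements induce the same permutations there. In \eqref{linear}, their factors $1+Q_\gamma$ commute with each other and with $\Alt(Y_0)$. Taking commutators, we find $\Alt(Y_0)\subset G$.

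Now suppose that $\Alt(Y)\subset G$ for some $Y\supset Y_0$. Let $y\in Y$ and $s\in S$ be such that $s*y$ indexes no non-zero row or column of $Q_s$. Take a $3$-cycle on $y$ and two of the $y_i$. Its conjugate by $\rho(s)$ is a $3$-cycle on $s*y$ and two points of $Y_0$. So $s*y$ can be added to $Y$. By \eqref{mu}, this applies to all the moves of Lemma \ref{chain-lemma}(i), and these reach every point of $B\times\ZZ/k$. Hence $G\supset\Alt(n)$. The same argument with $A'=1$ proves the first assertion of the proposition.

Assume that $\rho_0(\Gamma)=\Alt(n)$. Even permutation matrices are products of elementary matrices, so \eqref{linear}, applied to $S$, gives $G\subset\EL_n(R)$. It also gives $1+Q_t\in G$. The matrix $Q_t$ has at most one non-zero entry in each row and in each column, and by \eqref{mu} each $r_j$ occurs as an entry.

Conjugate $1+Q_t$ by a $3$-cycle on the row index of this entry and two indices not involved in $Q_t$, and multiply by $(1+Q_t)^{-1}$. Do the same with the column index. After renumbering by $\Alt(n)$, we find that $G$ contains
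\[
1+r_j(E_{24}-E_{54})\qquad\text{and}\qquad1+r_j(E_{12}-E_{13}).
\]
The commutator of $1+r_j(E_{12}-E_{13})$ with $1+r_0(E_{24}-E_{54})$ is $1+r_jE_{14}$. The conjugates of these matrices under $\Alt(n)$ generate $\EL_n(R)$.
\end{proof}

\subsection{Degrees and signs}

To a finite $\Gamma$-set $C$ we attach the invariant
\[
\iota(C)=(|C|,\sgn_C)\in\ZZ/2m\times\Hom(\Gamma,\ZZ/2).
\]
Let $\Delta$ be the subgroup generated by the invariants of all blocks. It is finite, so each of its elements is the sum of the invariants of a list of blocks. Fix one list for each element, and apply Proposition \ref{primitive} to all these lists at once.

For odd $k$, Lemma \ref{chain-lemma}(iv) and the relation $2\iota(B)=0$ give
\[
\iota(\Omega_k)=\iota(B)+\iota(\Gamma/U)+\iota(C_1)+\dots+\iota(C_l).
\]
As the list varies, this takes every value in $\Delta$. Increasing $k$ by $2$ increases $n$ by $2m$. So Proposition \ref{closing} yields:
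\begin{itemize}
\item[($*$)] both conclusions of Theorem \ref{main} hold for all large $n$ with $(n,0)\in\Delta$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to show that $(1,0)\in\Delta$. Take $n=2mn'$, with $n'$ large and prime to $2m$. Then $(n,0)=0\in\Delta$, so there is a chain $\Omega_k$ on which $\Gamma$ acts as $\Alt(n)$. By Lemma \ref{still-ports}, this action has a set of at least $2m$ ports.

Let $\ell$ be a prime factor of $2m$, and let $e\le2m$ be the largest power of $\ell$ dividing $n$. The $e$-element subsets of $\Omega_k$ form a transitive $\Gamma$-set, and a subset consisting of $e$ of the ports is a port in it. The sign character of this block is trivial, since $\Alt(n)$ is perfect. Its cardinality $\binom ne$ is prime to $\ell$, by Lucas's theorem. As $\ell$ varies, the invariants of these blocks generate $\ZZ/2m\times\{0\}$.
\end{proof}

\section{Zariski dense representations of knot groups}\label{knots}

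Let $G$ be a complex simple group of adjoint type, of rank $r$, and let $\varphi:\PSL_2(\CC)\to G$ be the principal homomorphism. Under $\varphi$, the Lie algebra $\g$ is a sum of $r$ modules of the form $V_e=\Sym^{2e}\CC^2$, with $e\ge1$. By Dynkin's classification \cite{Dynkin}, there are finitely many subalgebras of $\g$ containing $\varphi(\mk{sl}_2)$, and they are semisimple. The next lemma is a first-order form of the criterion used in \cite{LLM}.

\begin{lem}\label{criterion}
Let $\pi$ be a finitely generated group, let $\sigma:\pi\to\PSL_2(\CC)$ be Zariski dense, and put $\rho_0=\varphi\sigma$. Let $\mc Z\subset H^1(\pi,\g)$ be a subspace each of whose classes is tangent to an analytic curve of representations $\rho_s$. Assume that $\mc Z$ has non-zero image in $H^1(\pi,\g/\mk n)$ for every proper $\PSL_2$-submodule $\mk n\subset\g$. Then, for one of these curves, $\rho_s$ is Zariski dense for all small $s\neq0$.
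\end{lem}
\begin{proof}
Choose a class in $\mc Z$ which is non-zero in $H^1(\pi,\g/\mk n)$ for each of the finitely many proper subalgebras $\mk n\supset\varphi(\mk{sl}_2)$. Let $\rho_s$ be the corresponding curve, with derivative the cocycle $z$. Suppose that $\rho_{s_i}$ is not dense, for a sequence of non-zero $s_i\to0$, and let $\mk l_i$ be the Lie algebra of the Zariski closure of its image.

By Jordan's theorem, the finite subgroups of $G$ satisfy a common law, which $\rho_0(\pi)$ does not satisfy. So $\mk l_i\neq0$ for large $i$. Passing to a subsequence, $\mk l_i$ converges to a proper non-zero subalgebra $\mk l$ which is invariant under $\rho_0$. The normalizer $\mk n$ of $\mk l$ is proper and contains $\varphi(\mk{sl}_2)$. So $\mk n$ is semisimple, and so is its ideal $\mk l$. The $G$-orbit of a semisimple subalgebra is open in the variety of subalgebras \cite{Richardson}, so it contains $\mk l_i$ for large $i$.

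In a chart of this orbit centered at $\mk l$, the points $\mk l_i$ are vectors $v_i\in\g/\mk n$ tending to $0$. They are fixed by $\rho_{s_i}$, so for each generator $\gamma$ of $\pi$
\[
(\Ad\rho_0(\gamma)-1)v_i+s_iz(\gamma)=o(|v_i|+|s_i|)\qquad\text{in }\g/\mk n.
\]
Since $\g/\mk n$ has no invariant vectors, $v_i/s_i$ is bounded. Passing to a limit shows that $z$ is a coboundary in $\g/\mk n$, a contradiction.
\end{proof}

An essential torus in the exterior of a knot $K$ cuts it into a piece $M_1$, adjacent to $K$, and the exterior $M_2$ of a non-trivial companion knot, with meridian $\mu'$ and longitude $\lambda'$. The group $H_1(M_1)$ is freely generated by the meridian $\mu_K$ and by $\lambda'$, and $\mu'=\omega\mu_K$, where $\omega$ is the winding number. Replacing $M_2$ by a solid torus with meridian $\lambda'$ gives another knot in $S^3$, whose group is the proper quotient of the group of $K$ obtained by abelianizing $\pi_1(M_2)$. We call this operation \emph{untying} the torus.

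\begin{prop}\label{knot-curve}
Let $J$ be a non-trivial knot with group $\pi$. Suppose that every essential torus in its exterior has winding number zero, and that untying it gives the trivial knot. Then there is an analytic curve $\rho_s:\pi\to G$ such that $\rho_s$ is Zariski dense for small $s\ne0$, while $\rho_0$ has image in $\varphi(\PSL_2)$ and the tangent class is non-zero. Moreover $\rho_s(\mu_J)=\exp X_s$, where $X_s\in\g$ is analytic in $s$ and is fixed by $\rho_s(\lambda_J)$.
\end{prop}
\begin{proof}
We apply Lemma \ref{criterion} in each of the three possible cases.

\smallskip\noindent
\emph{Torus knots.} The quotient $\ov\pi=\ZZ/a*\ZZ/b$ of $\pi$ by its center, where $a\ge2$ and $b\ge3$, is a Fuchsian lattice in which $\mu_J$ is parabolic and $\lambda_J$ is a power of $\mu_J$. Let $\sigma$ be this embedding. The scheme $\Hom(\ov\pi,G)$ is smooth, and
\[
\dim H^1(\ov\pi,V_e)=2\big(e-\lfloor e/a\rfloor-\lfloor e/b\rfloor\big)-1>0.
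\]
So we can take $\mc Z=H^1(\ov\pi,\g)$. The last assertion holds because $\exp$ is a local isomorphism at nilpotent elements.

\smallskip\noindent
\emph{Hyperbolic knots.} Let $\sigma$ be the holonomy and let $\ZZ^2$ be the peripheral subgroup. By \cite[Theorem 0.1]{MFP}, $H^1(\pi,V_e)$ has dimension one and $H^2(\pi,V_e)\to H^2(\ZZ^2,V_e)$ is injective.

The tangent space to $\Hom(\ZZ^2,G)$ at $\rho_0$ has dimension $\dim G+r$. The pairs $(\exp X,\exp Y)$, with $X$ regular and $[X,Y]=0$, give a submanifold of this dimension through that point. So $\Hom(\ZZ^2,G)$ is smooth there and coincides locally with this submanifold. The obstructions to deforming $\rho_0$ vanish on $\ZZ^2$, hence they vanish. We take $\mc Z=H^1(\pi,\g)$.

\smallskip\noindent
\emph{Satellite knots.} Using \cite{KM}, Boyer--Zhang \cite{BZ} and Dunfield--Garoufalidis \cite{DG} proved that the $A$-polynomial of $J$ has a factor other than $L-1$. So there is an irreducible $\sigma:\pi\to\SL_2(\CC)$ sending some peripheral element to a matrix with transcendental trace. The peripheral image is then Zariski dense in a maximal torus $\mathbb T$. Since $\mu_J$ normally generates $\pi$, the image of $\sigma$ is not contained in the normalizer $N(\mathbb T)$. Hence $\sigma$ is Zariski dense.

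Let $T$ be an essential torus, with $M_1,M_2,\mu',\lambda'$ as above. The group $\sigma(\pi_1M_2)$ is not abelian, for otherwise $\sigma$ would factor through the group of the trivial knot. In particular $\sigma(\mu')\neq\pm1$.

We claim that $H^0(M_1,V_e)=0$. A non-zero invariant vector would have weight zero for $\mathbb T$, which would force $\sigma(\pi_1M_1)\subset N(\mathbb T)$. Since $\mu'$ is null-homologous in $M_1$, we would get $\sigma(\mu')\in\mathbb T$, and then $\sigma(\lambda')\in\mathbb T$, because it commutes with $\sigma(\mu')$. So $\sigma(\pi_1M_1)\subset\mathbb T$ and $\sigma(\mu')=1$, a contradiction.

Let $\eta\in V_1\cong\mk{sl}_2$ be the traceless part of $\sigma(\mu')$. Then $\eta^e\in H^0(T,V_e)$. If $\pi_1(M_2)$ fixed $\eta^e$, it would act on $\eta$ by a character. This character is trivial on $\mu'$, hence trivial, and $\sigma(\pi_1M_2)$ would be abelian. So $\eta^e\notin H^0(M_2,V_e)$, and the Mayer--Vietoris map $H^0(T,V_e)\to H^1(\pi,V_e)$ is non-zero for every $e\geq1$.

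We take for $\mc Z$ the image of $H^0(T,\g)$. The class of $Y\in H^0(T,\g)$ is tangent, up to sign, to the curve obtained by conjugating $\rho_0|_{\pi_1M_2}$ by $\exp(sY)$. This curve is constant on the peripheral subgroup, whose image lies in $\varphi(\mathbb T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{knot-intro}]
Let $K$ be the given knot. A knot group maps onto only finitely many knot groups \cite{AL}, and knot groups are Hopfian. After replacing $\pi$ by a quotient, we may therefore assume that untying any essential torus of $K$ gives the trivial knot.

Among $K$ and its companions of non-zero winding number, choose an innermost one $J$, which exists by Haken finiteness. Let $\omega$ be its winding number. Winding numbers multiply, so every essential torus of $J$ has winding number zero. Untying such a torus makes $J$ trivial, for otherwise it would turn $K$ into a non-trivial knot. So Proposition \ref{knot-curve} applies to $J$. If $J\neq K$, we extend $\rho_s$ over the piece between $J$ and $K$ by the abelian representation
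\[
\mu_K\mapsto\exp(X_s/\omega),\qquad\lambda_J\mapsto\rho_s(\lambda_J).
\]

We obtain an analytic curve of representations of $\pi$ in $G$ which are Zariski dense for small $s\ne0$. These have closed conjugacy classes, as does $\rho_0$, and the tangent class is non-zero. So the curve is not constant in the character variety. Thus $\pi$ has Zariski dense representations in $G$ which are not locally rigid, and infinitely many of them up to automorphisms of $G$. By \cite[Theorem 4.1]{LLM}, a finitely generated group with such a non-rigid representation in the adjoint group of type $\mathsf X$ maps onto $\mathsf X(p^e)$ for all large $p$ and infinitely many $e$.

For a product of simple adjoint groups, choose dense representations in the factors, no two of which differ by an isomorphism. Their product is dense, by Goursat's lemma. Finally, $H^2(\pi,C)=0$ for every finite abelian group $C$ with trivial action. So the representation lifts to every connected semisimple group with the given adjoint quotient, and the lift is Zariski dense.
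\end{proof}

\end{document}
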